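\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs,enumerate}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\LL}{\mathscr L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\jump}{\mathrm{jumping}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}
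\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{N\'eron--Severi jumping loci over nonarchimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maulik and Poonen proved that in a $p$-adic family with good reduction, the fibers of nongeneric Picard number lie over a nowhere dense set. We prove this for every smooth proper family over a smooth base, with any reduction, over every complete nonarchimedean field of any characteristic. The only exceptions occur over finite extensions of $\Q_p$ of degree less than $b_2-\rho$, and exceptions occur over every finite extension of $\Q_p$. We also prove the conjecture of Maulik and Poonen on the local structure of the jumping locus. In characteristic $0$, we obtain nowhere density for motivated cycles of all codimensions, and hence for Mumford--Tate groups of abelian varieties.
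\end{abstract}

\maketitle

\section{Introduction}

\subsection{The jumping locus}

Write $\rho(X)$ for the Picard number of a smooth proper variety $X$, always computed over an algebraically closed field, and $b_i(X)$ for its Betti numbers. Let $B$ be an irreducible variety over a field $L$, with generic point $\eta$, and let $\cX\to B$ be smooth and proper. Every fiber satisfies $\rho(\cX_b)\ge\rho(\cX_\eta)$, and the \defi{jumping locus} is
\[
 B(L)_\jump:=\{b\in B(L):\rho(\cX_b)>\rho(\cX_\eta)\}.
\]
Andr\'e \cite{And96} showed that this is not all of $B(L)$ when $L$ is algebraically closed of characteristic $0$. Ambrosi \cite{Amb} and Christensen \cite{Chr} did the same for algebraically closed $L\not\simeq\overline{\F}_p$ of characteristic $p$.

Maulik and Poonen \cite[Theorem~1.7]{MP} found a stronger statement over the completed algebraic closure of a discretely valued field of mixed characteristic: if the family has a smooth proper model, then the jumping locus is nowhere dense among the integral points of the base. Yamashita \cite{Yam} extended this to semistable models. Christensen \cite[Theorem~1.0.3]{Chr} proved an analogue over the integral closure of $k[[t]]$ in characteristic $p$, for the integral points of a dense open part of a smooth model over a curve. Related recent results for particular Shimura varieties are in \cite{Fu,Tow}.

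Our main theorem needs no model, and it determines the ground fields over which the statement holds. By a \defi{nonarchimedean field} we mean a field complete for a nontrivial nonarchimedean absolute value.

\begin{theorem}\label{T:main}
Let $L$ be a nonarchimedean field of any characteristic. Let $B$ be a smooth connected $L$-variety, and let $\cX\to B$ be smooth and proper. If $L$ is a finite extension of $\Q_p$, assume that
\[
 [L:\Q_p]\ge b_2(\cX_\eta)-\rho(\cX_\eta).
\]
Then $B(L)_\jump$ is nowhere dense in $B(L)$.
\end{theorem}

The hypothesis cannot be dropped for any $p$-adic field, and its right side cannot in general be lowered by $1$:

\begin{theorem}\label{T:sharp}
Let $L$ be a finite extension of $\Q_p$.
\begin{enumerate}[\upshape (a)]
\item There is a smooth projective family over a smooth connected $L$-variety $B$ whose jumping locus is dense in a nonempty open subset of $B(L)$.
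\item If $p$ is odd and $L/\Q_p$ is unramified of degree $2$, there is such a family with $b_2(\cX_\eta)-\rho(\cX_\eta)=3$.
\end{enumerate}
\end{theorem}

\begin{remark}
Over $\mathbb R$ and $\C$, CM elliptic curves give somewhere dense jumping loci (cf.\ \cite[Remark~1.8]{MP}). So among fields complete for a nontrivial absolute value, nowhere density can fail exactly over the local fields of characteristic $0$. We do not claim that the bound in Theorem~\ref{T:main} is attained for every $L$.
\end{remark}

\begin{corollary}\label{C:closed}
Let $k$ be an algebraically closed field with a nontrivial nonarchimedean absolute value. For every smooth proper family over an irreducible $k$-variety $B$, the jumping locus is nowhere dense in $B(k)$.
\end{corollary}

\begin{proof}
The smooth locus of $B_{\mathrm{red}}$ is open and dense in the analytic topology, and $B(k)$ is dense in $B(\widehat k)$. Apply Theorem~\ref{T:main} over $\widehat k$.
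\end{proof}

For $k=\C_p$, Maulik and Poonen predicted Corollary~\ref{C:closed} as a consequence of a more precise conjecture, made at the end of \cite[\S4]{MP}. We prove that conjecture too.

\begin{theorem}\label{T:local}
Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$. Let $\cX\to B$ be a smooth proper family over an irreducible $K$-variety, and let $b_0\in B(\overline K)$ be a smooth point. Then there are a polydisk neighborhood $U\subseteq B(\overline K)$ of $b_0$ and a finitely generated group $\Lambda$ of tuples of power series, convergent on $U$ and with coefficients in a finite extension of $K$, such that
\[
 U\cap B(\overline K)_\jump=\bigcup_{0\ne\lambda\in\Lambda}\{b\in U:\lambda(b)=0\}.
\]
\end{theorem}

\subsection{Cycles of higher codimension}

For $X$ smooth and projective in characteristic $0$, let $\rho^r(X)$ and $\mu^r(X)$ be the dimensions of the spaces of algebraic and of motivated classes in degree $2r$, over an algebraic closure. Section~\ref{S:notation} recalls the latter notion.

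\begin{theorem}\label{T:higher}
Let $L$ be a nonarchimedean field of characteristic $0$. Let $B$ be a smooth connected $L$-variety, and let $\cX\to B$ be smooth and projective.
\begin{enumerate}[\upshape (a)]
\item Fix $r$. If $L$ is finite over $\Q_p$, assume $[L:\Q_p]\ge b_{2r}(\cX_\eta)-\mu^r(\cX_\eta)$. Then $\{b\in B(L):\mu^r(\cX_b)>\mu^r(\cX_\eta)\}$ is nowhere dense. If the variational Hodge conjecture holds in codimension $r$, then $\{b\in B(L):\rho^r(\cX_b)>\rho^r(\cX_\eta)\}$ is nowhere dense too.
\item Suppose the fibers are geometrically connected. If $L$ is finite over $\Q_p$, assume $[L:\Q_p]\ge(\sum_i b_i(\cX_\eta))^4$. Then for all $b$ in a dense open subset of $B(L)$, we have $\mu^r(\cX_b^n)=\mu^r(\cX_\eta^n)$ for all $r$ and $n$ simultaneously.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (b) says that Andr\'e's motivic Galois group drops only on a nowhere dense set. Hodge classes on abelian varieties are motivated \cite[Th\'eor\`eme~0.6.2]{And96}, so the same holds for the Mumford--Tate group in an abelian scheme. This was proposed, for the good reduction locus, in \cite[Remark~1.14]{MP}.
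\end{remark}

\begin{remark}
For algebraic cycles of arbitrary codimension, our result remains conditional. The corresponding result in \cite[\S9]{MP} assumes good reduction and the $p$-adic variational Hodge conjecture, which is shown there to imply the classical conjecture that we use.
\end{remark}

\subsection{The approach}

We keep the plan of \cite{MP}: put the cycle classes of all nearby fibers into one finite-dimensional space of flat sections, and then study the values of the resulting power series. Both steps need new proofs.

In mixed characteristic, the special fiber of a model is replaced by the Hyodo--Kato cohomology of the total space over a small polydisk. That cohomological invariants are constant on small polydisks is a known theme \cite{Kis,Shi}. A specialization argument then reaches all fields of characteristic $0$, and a differential argument gives the bound on $[L:\Q_p]$. In characteristic $p$, we combine Kedlaya's semistable reduction theorem with an interpolation argument for Witt vectors. As in \cite{Chr}, the final step is Morrow's lifting theorem for line bundles.

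\subsection{Outline of the article}

Section~\ref{S:notation} fixes notation. Section~\ref{S:flat} constructs the space of flat sections in characteristic $0$, and Section~\ref{S:series} proves two statements on power series. Section~\ref{S:zero} proves Theorem~\ref{T:higher} and the characteristic $0$ case of Theorem~\ref{T:main}, and Section~\ref{S:p} treats characteristic $p$. Sections \ref{S:examples} and~\ref{S:local} prove Theorems \ref{T:sharp} and~\ref{T:local}.

\section{Notation and basic facts}\label{S:notation}

Throughout, $C$ is an algebraically closed nonarchimedean field, with valuation ring $\cO_C$ and maximal ideal $\mm$. When $L$ is given, $C$ is its completed algebraic closure. In characteristic $0$, let $Q$ be the closure of $\Q$ in $C$. Thus $Q=\Q_p$ if the residue characteristic is $p$, and otherwise $Q=\Q$ with the trivial absolute value.

In Theorems \ref{T:main} and~\ref{T:higher} we may assume $B(L)\ne\emptyset$, so $B_C$ is irreducible. A nonzero power series cannot vanish on an open subset of $L^d$. Hence we may discard the points lying in any proper closed subvariety of $B_C$.

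For a smooth projective family in characteristic $0$, let $\cH^i$ be the relative de Rham cohomology, with its Hodge filtration $\Fil^\bullet$ and Gauss--Manin connection $\nabla$.

Let $X$ be smooth and projective over an algebraically closed field of characteristic $0$. A class in $H_\dR(X)$ is \defi{motivated} if it has the form $\mathrm{pr}_{X*}(\alpha\cup *\beta)$. Here $\alpha$ and $\beta$ are rational algebraic classes on $X\times Y$ for some smooth projective $Y$, and $*$ is the Lefschetz involution for a product polarization. We use the following facts from \cite{And96}.
\begin{enumerate}[(M1)]
\item The motivated classes of degree $2r$ form a $\Q$-vector space that contains the algebraic classes and is unchanged by algebraically closed extension. Over $\C$ they are Hodge classes in $H^{2r}(X(\C),\Q(r))$. In particular they lie in $\Fil^r$, those independent over $\Q$ are independent over the ground field, and $\mu^1=\rho$.
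\item In a smooth projective family over a connected complex variety, a global section of $R^{2r}f_*\Q(r)$ that is motivated at one point is motivated at every point \cite[Th\'eor\`eme~0.5]{And96}.
\item A motivated class on the generic fiber of a family spreads out, over a dense open subset of the base, to a flat section all of whose values are motivated. (Spread out $Y$, $\alpha$, $\beta$, and the polarizations.)
\end{enumerate}

\section{Flat sections in characteristic $0$}\label{S:flat}

\subsection{Goal of this section}

\begin{proposition}\label{P:flat}
Let $C$ have characteristic $0$, and let $\cX\to B$ be a smooth projective family over a smooth irreducible $C$-variety. Every $C$-point $b_0$ of some dense open subvariety has a polydisk neighborhood $U$, on which $\cH^{2r}$ has a flat basis, with the following property. If finitely many flat sections, each motivated at some point of $U$, are linearly dependent over $C$, then they are linearly dependent over $Q$. In particular, the $Q$-span of all such sections has dimension at most $b_{2r}(\cX_\eta)$.
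\end{proposition}

A dense open subvariety of $B$ is finite \'etale over an open subvariety $B_1$ of affine space. This cover splits over small polydisks, so it suffices to treat $\cX\to B_1$. Thus we may assume that $B=\Spec C[x_1,\dots,x_d,1/g]$, that each $\cH^i$ is free, and that on $\bigoplus_i\cH^i$ we have $\nabla=d+g^{-1}\sum_j P_j\,dx_j$, where the $P_j$ are matrices of polynomials. After translating and rescaling, $b_0=0$ and
\begin{equation}\label{E:normal}
 g(0)=1,\text{ and all coefficients of $g-1$ and of the $P_j$ lie in $\mm$.}
\end{equation}
Put $\varpi=p$ if the residue characteristic is $p$, and otherwise choose any nonzero $\varpi\in\mm$. Let $\Theta(x)$ be the fundamental matrix of flat sections with $\Theta(0)=1$. All partial derivatives of $\Theta^{\pm1}$ at $0$ are integral, so $\Theta^{\pm1}$ converges on $U:=\{x:\max|x_j|<|\varpi|\}$. We must prove:

\begin{claim}\label{Cl}
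Assume \eqref{E:normal}. For $1\le i\le m$, let $\beta_i\in U$, and let $z_i\in H^{2r}_\dR(\cX_{\beta_i})$ be motivated. If the vectors $w_i:=\Theta(\beta_i)^{-1}z_i$ are dependent over $C$, then they are dependent over $Q$.
\end{claim}

Let $K_1$ be the algebraic closure of $\Q(\varpi)$ in $C$, and let $K$ be its completion. The next two subsections treat data defined over $K_1$.

\subsection{Residue characteristic $p$}

Here $K=\C_p$, and we may assume $C=K$. Let $F$ be the completed maximal unramified extension of $\Q_p$. We use Hyodo--Kato cohomology in the following form.

\begin{theorem}[{\cite[Theorem~1.7]{BGV}; see also \cite[\S1.1]{CN}}]
There is a contravariant functor $H_\HK$ from smooth quasi-compact dagger varieties over $\C_p$ to graded $F$-algebras with a Frobenius-semilinear automorphism $\varphi$, together with a natural isomorphism of algebras $H_\HK(Y)\otimes_F\C_p\simeq H_\dR(Y)$. For projective space, it is crystalline cohomology.
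\end{theorem}

Let $\mathrm T^r(Y):=H^{2r}_\HK(Y)^{\varphi=p^r}\subseteq H^{2r}_\dR(Y)$. Since $F^{\varphi=1}=\Q_p$, the map $\mathrm T^r(Y)\otimes_{\Q_p}\C_p\to H^{2r}_\dR(Y)$ is injective. These spaces are stable under pullback and cup product.

If $Y$ is projective, then $\mathrm T^1(Y)$ contains the ample classes, by pullback from projective space. If $Y$ is also connected of dimension $n$, the $n$th power of an ample class shows that the trace is defined over $F$ and satisfies $\mathrm{tr}\circ\varphi=p^n\varphi\circ\mathrm{tr}$. By Poincar\'e duality, the spaces $\mathrm T^r$ are stable under pushforward between smooth projective varieties. By resolution of singularities, they contain the algebraic classes. They are stable under Lefschetz involutions as well, so they contain the motivated classes.

Choose a closed polydisk $D\subset U$ containing $0$ and all $\beta_i$, and give $\cX_D$ its dagger structure. Every $\cH^i$ has a flat basis on the larger polydisk $U$. By the overconvergent Poincar\'e lemma, the spectral sequence $H^a_\dR(D,\cH^i)\Rightarrow H^{a+i}_\dR(\cX_D)$ identifies $H^i_\dR(\cX_D)$ with the flat sections of $\cH^i$. So for every $\beta\in D$, restriction $H_\dR(\cX_D)\to H_\dR(\cX_\beta)$ is bijective. Hence the same is true for $H_\HK$, and therefore for $\mathrm T^r$. Thus parallel transport carries $\mathrm T^r(\cX_{\beta_i})$ to $\mathrm T^r(\cX_0)$. All $w_i$ lie in $\mathrm T^r(\cX_0)$, and the claim follows.

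\subsection{Residue characteristic $0$}

The data are now defined over a finite extension of $\Q(\varpi)$. Choose a uniformizer $\tau$ in that field and a complex embedding of its residue field. Its elements become convergent Laurent series in $\tau$, and by (M3) we obtain a family of complex data over a punctured disk.

By \eqref{E:normal}, the matrices $g^{-1}P_j$ are holomorphic near $(\tau,x)=(0,0)$, and hence so is $\Theta^{\pm1}$. Each $\beta_i(\tau)$ is holomorphic and vanishes at $0$. Thus $w_i$ is the Laurent expansion of a meromorphic germ $w_i(\tau)$. For small $\tau\ne0$, the value $w_i(\tau)$ is the parallel transport of a motivated class, so it lies in $H^{2r}(\cX_{\tau,0}(\C),\Q(r))$.

If $w_1\wedge\dots\wedge w_m=0$, then for each small $\tau\ne0$ the $w_i(\tau)$ satisfy a nontrivial $\Q$-linear relation. One relation occurs for uncountably many $\tau$, so it holds identically.

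\subsection{Proof of Claim~\ref{Cl} in general}

Spread out all the data over a smooth finitely generated $K_1$-subalgebra $R\subset C$, using (M3), and let $T=\Spec R$. The inclusion $R\subset C$ defines a point $t$ of the Berkovich space of $T_K$. The inequalities in \eqref{E:normal} and the conditions $\beta_i\in U$ are strict, so they hold on a connected open neighborhood $T'$ of $t$.

The matrix $\Theta$ converges on $T'\times U$. The Gauss--Manin connection on $T'\times U$ relative to $K$ is integrable, so $\Theta$ is a horizontal isomorphism from the pullback of $\cH^{2r}|_{T'\times\{0\}}$ to $\cH^{2r}$. Consequently the $w_i$ are flat sections over $T'$.

A flat section over $T'$ that vanishes somewhere vanishes identically. Indeed, its zero locus is a closed analytic subset, so it contains a $K$-point, and there all Taylor coefficients vanish. Apply this to $w_1\wedge\dots\wedge w_m$, which vanishes at $t$. Since $T(K_1)$ is dense in $T(K)$, there is a $K_1$-point $t'\in T'$, and the $w_i(t')$ are dependent. The cases already treated give a nontrivial relation $\sum a_iw_i(t')=0$ with $a_i\in Q$. The flat section $\sum a_iw_i$ then vanishes at $t$. This proves Claim~\ref{Cl} and Proposition~\ref{P:flat}.

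\section{Values of power series}\label{S:series}

\subsection{Characteristic $0$}

The following refines \cite[Proposition~5.1]{MP}.

\begin{proposition}\label{P:series0}
Let $L$ have characteristic $0$, and let $\Lambda$ be a finite-dimensional $Q$-subspace of $C\langle u_1,\dots,u_d\rangle^n$. If $Q=\Q_p$, assume $[L:\Q_p]\ge\dim\Lambda$. Then the set of $u\in\cO_L^d$ at which evaluation $\Lambda\to C^n$ is injective is open and dense.
\end{proposition}

\begin{proof}
Give $\Lambda$ the Gauss norm. Let $j^k_u(\lambda)$ be the tuple of values at $u$ of all partial derivatives of $\lambda$ of order at most $k$. Then $|j^k_u(\lambda)-j^k_{u'}(\lambda)|\le|u-u'|\,\|\lambda\|$. All norms on a finite-dimensional $Q$-vector space are equivalent. So if $j^k_u$ is injective on a subspace $\Lambda'$, there is $c>0$ with $|j^k_{u'}(\mu)|\ge c\|\mu\|$ for all $\mu\in\Lambda'$ and all $u'$ near $u$. In particular the rank of $j^k_u$ is lower semicontinuous, which gives openness.

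Let $V\subseteq\cO_L^d$ be nonempty and open. At any one point, $j^m$ is injective for large $m$. Shrinking $V$, we may assume that $j^m$ is injective throughout $V$ and that $j^0,\dots,j^m$ have constant rank on $V$.

Fix $u\in V$, and suppose that $0\ne\lambda\in\ker j^k_u$ with $k<m$. Let $\Lambda'$ be a complement to $\ker j^k_u$. By constancy of the rank, for small $w\in L^d$ there is $\mu_w\in\Lambda'$ with
\[
 j^k_{u+w}(\lambda)=j^k_{u+w}(\mu_w),\qquad\text{and then}\qquad \|\mu_w\|=O(|w|).
\]
If $Q$ is trivially valued, this forces $\mu_w=0$ for small $w$. Then $\lambda=0$, a contradiction.

If $Q=\Q_p$, replace $w$ by $p^aw$, divide by $p^a$, and let $a\to\infty$. We find that the directional derivative $j^k_u(\partial_w\lambda)$ lies in the closed subspace $j^k_u(\Lambda')$, for every $w\in L^d$. These derivatives form an $L$-vector space, whereas $\dim_{\Q_p}\Lambda'<[L:\Q_p]$. So they vanish, and $\lambda\in\ker j^{k+1}_u$. By induction, $\ker j^0_u\subseteq\ker j^m_u=0$.
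\end{proof}

\subsection{Witt vectors}\label{S:witt}

Let $C$ have characteristic $p$, with valuation $v$, and fix $t\in C$ with $v(t)=1$. Let $\bA=W(\cO_C)$. For real $r\ge1$, the formula
\[
 v_r\Bigl(\sum p^i[a_i]\Bigr)=\min_i\,(v(a_i)+ir)
\]
defines a multiplicative valuation on $\bA[1/p]$ \cite[\S1.4]{FF}. Let $\bB$ be the completion of $\bA[1/p]$ for all the $v_r$. For $a\in\bB$, the ratio $v_r(a)/r$ is nonincreasing in $r$. The ring $\bA$ is complete for each $v_r$, and
\begin{equation}\label{E:A}
 \bA=\{a\in\bB:v_r(a)\ge0\text{ for all }r\}.
\end{equation}
To see this, approximate such an $a$ for $v_r$, with $r$ large, by an element of $\bA[1/p]$. The terms with $i<0$ of the approximation have $v_{r'}\ge r-r'$ for $r'\le r$. So $a$ is in the closure of $\bA$.

Extend $v_r$ to vectors and power series by taking the infimum over coefficients. Call a set of these \defi{moderate} if there is $c$ such that $v_r\ge-cr\log(2r)$ on the set for all $r\ge1$. For $u\in\mm^d$, write $[u]=([u_1],\dots,[u_d])$.

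\begin{proposition}\label{P:seriesp}
Let $\Lambda$ be a finite free $\Z_p$-module, and let $\lambda\mapsto s_\lambda$ be a $\Z_p$-linear map $\Lambda\to\bB[[Z_1,\dots,Z_d]]^h$ with moderate image. Call $\lambda$ primitive if $\lambda\notin p\Lambda$. Let $J$ be the set of $u\in\mm^d$ such that $s_\lambda([u])\in\bA^h$ for some primitive $\lambda$. If the closure of $J$ contains $(t\F_p[[t]])^d$, then $s_\lambda\in\bA[[Z]]^h$ for some primitive $\lambda$.
\end{proposition}

\begin{proof}
The primitive elements form a compact set, and $s_\lambda([u])$ is continuous in $(\lambda,u)$. So $J$ is closed, and it contains $(t\F_p[[t]])^d$.

We first reduce to $d=1$. If the conclusion fails, compactness gives $k$ such that for every primitive $\lambda$, some coefficient of $s_\lambda$ of degree at most $k$ is not in $\bA^h$. Substitute $Z_i=Z^{e_i}$, where $e_i=e+(k+1)^i$ and $e>k(k+1)^d$. No monomial of degree at most $k$ is identified with another monomial. So the substituted series form a counterexample in one variable.

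Now write $s_\lambda=\sum_k a_k(\lambda)Z^k$. Let $N$ be large, and put $r=N^5$ and $E=cr\log(2r)$. Consider the $p^{N^2}$ points $t^{N^4}f(t)$, where $f\in\F_p[t]$ has degree less than $N^2$. Choose a suitable primitive $\lambda$ for each. There are only $p^{N\rk\Lambda}$ classes modulo $p^N$. So there are $N^2$ of these points, say $u_i$, whose elements $\lambda$ are all congruent modulo $p^N$ to a single primitive $\lambda_N$. Since $Nr\ge E$, we have
\[
 v_r\bigl(s_{\lambda_N}([u_i])\bigr)\ge0,\qquad v_r([u_i])\ge N^4,\qquad v_r([u_i]-[u_j])\le v(u_i-u_j)<N^4+N^2\quad(i\ne j).
\]

Work in the completion of the fraction field of $\bA$ for $v_r$. Weierstrass division gives
\[
 s_{\lambda_N}=I+G\prod_i(Z-[u_i]),
\]
where $v_r(G)\ge-E$ and $I$ is the interpolating polynomial of degree less than $N^2$. Fix $k$. By Lagrange's formula, the coefficient of $Z^k$ in $I$ has valuation at least
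\[
 (N^2-1-k)N^4-(N^2-1)(N^4+N^2)\ge-(k+1)N^4.
\]
The coefficient of $Z^k$ in the second term has valuation at least $(N^2-k)N^4-E$, which is positive for large $N$. Thus $v_r(a_k(\lambda_N))/r\ge-(k+1)/N$. By monotonicity, the same inequality holds with $r$ replaced by any $r'\le N^5$.

Let $\lambda$ be a limit point of the $\lambda_N$. Then $v_{r'}(a_k(\lambda))\ge0$ for all $k$ and $r'$, and \eqref{E:A} finishes the proof.
\end{proof}

\section{Proofs in characteristic $0$}\label{S:zero}

Given a smooth projective family over a smooth irreducible $C$-variety $B$ and a point $b\in B(C)$, choose a countable algebraically closed field of definition $k_0$ for both, and embed $k_0$ in $\C$. By (M1), the motivated classes on powers of $\cX_b$ become Betti classes. We may therefore speak of their monodromy orbits. The next lemma uses formal flat sections to pass from $C$ to $\C$, as in \cite[\S9]{MP}.

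\begin{lemma}\label{L:hodge}\hfill
\begin{enumerate}[\upshape (a)]
\item If the formal flat extension of a motivated class $z\in H^{2r}_\dR(\cX_b)$ lies in $\Fil^r$, then $z$ has finite monodromy orbit.
\item If every motivated class in $H^{2r}_\dR(\cX_b)$ has finite orbit, then $\mu^r(\cX_b)=\mu^r(\cX_\eta)$. Under the variational Hodge conjecture, also $\rho^r(\cX_b)=\rho^r(\cX_\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The formal extension is defined over $k_0$, so the hypothesis holds over $\C$. By analytic continuation, the flat extension of $z$ lies in $\Fil^r$ on the whole universal cover of $B(\C)$. So the orbit consists of Hodge classes. It lies in a lattice and has constant norm for a polarization form, which is definite on Hodge classes. Hence it is finite.

(b) After a connected finite \'etale base change, these classes are global sections. By (M2) they are motivated at a complex point above the generic point of $B_{k_0}$. So $\mu^r(\cX_b)\le\mu^r(\cX_\eta)$. Motivated classes on the geometric generic fiber have finite orbits by (M3), so (M2) gives the opposite inequality as well. The variational Hodge conjecture is the analogue of (M2) for algebraic classes, and the same argument applies to them.
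\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:higher}(a)]
Shrink $B_C$ so that Proposition~\ref{P:flat} applies at every point. By (M3), we may also assume that a basis of the motivated classes on the geometric generic fiber spreads out over a finite \'etale cover. Around any remaining $b_0\in B(L)$, choose a closed polydisk $U$, with coordinates defined over $L$, that has the property in Proposition~\ref{P:flat}, splits this cover, and trivializes $\cH^{2r}/\Fil^r$.

Let $\Lambda$ be the $Q$-span of the flat sections that are motivated somewhere on $U$. Let $\Lambda_0$ be the subspace of sections lying in $\Fil^r$ on all of $U$. It contains the generic motivated classes, so
\[
 \dim_Q\Lambda/\Lambda_0\le b_{2r}(\cX_\eta)-\mu^r(\cX_\eta).
\]
View $\Lambda/\Lambda_0$ as a space of sections of $\cH^{2r}/\Fil^r$. By Proposition~\ref{P:series0}, evaluation is injective on it at all $b$ in a dense open subset of $U(L)$. A motivated class at such a $b$ lies in $\Fil^r$, so its flat extension belongs to $\Lambda_0$. Apply Lemma~\ref{L:hodge}.
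\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} in characteristic $0$]
By Chow's lemma and resolution of singularities, over a dense open subvariety of $B$ there is a smooth projective family mapping birationally to $\cX$ on each fiber. The number $b_2-\rho$ is the corank of the $\ell$-primary Brauer group, so it is a birational invariant \cite[\S7]{Gro}. Hence the two families have the same jumping locus and the same bound on $[L:\Q_p]$. Apply Theorem~\ref{T:higher}(a) with $r=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:higher}(b)]
We may assume that the fibers have positive dimension. Apply the proof of (a) to the fourth fiber power of $\cX$, in every degree. We obtain a dense open set of points $b$ such that every motivated class on $\cX_b^4$ has finite monodromy orbit. Fix such a $b$, and let $V=H^*(\cX_b(\C),\Q)$.

Let $G\subseteq\mathrm{GL}(V)$ be the motivic Galois group. It is reductive, it contains the Mumford--Tate group $H$ of $V$, and its invariants in twisted tensor spaces are the motivated classes \cite[\S\S4.6, 6.2]{And96}. Let $M$ be the connected algebraic monodromy group. It is semisimple, and it is normalized by the generic Mumford--Tate group, which is connected and contains $H$ \cite[\S5]{And92}. Denote the Lie algebras by $\mathfrak g$, $\mathfrak h$, $\mathfrak m$.

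Choose a $G$-equivariant projector of $\End V$ onto $\mathfrak g$. By the K\"unneth formula and Poincar\'e duality, it is a motivated class on $\cX_b^4$. So $M$ fixes it, and $[\mathfrak m,\mathfrak g]\subseteq\mathfrak g$. Thus $\mathfrak m\cap\mathfrak g$ is an ideal of $\mathfrak m$; let $\mathfrak m'$ be the complementary ideal.

The generic Mumford--Tate group preserves $\mathfrak m'$. So on a finite \'etale cover, $\mathfrak m'$ underlies a polarizable variation of Hodge structure with a lattice. Since $[\mathfrak h,\mathfrak m']\subseteq\mathfrak m'\cap\mathfrak g=0$, this variation has type $(0,0)$, and hence finite monodromy. Therefore $[\mathfrak m,\mathfrak m']=0$, which forces $\mathfrak m'=0$ and $M\subseteq G$.

The group $M$ fixes the polarization class, so it acts trivially on Tate twists. Hence it fixes every motivated class on every power of $\cX_b$. Apply Lemma~\ref{L:hodge}(b) to the fiber powers.
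\end{proof}

\section{Proof of Theorem~\ref{T:main} in characteristic $p$}\label{S:p}

Fix $t\in L$ with $0<|t|<1$, and use the notation of Section~\ref{S:witt}. Lift the residue field of $C$ to a subfield $k\subset\cO_C$, and let $W=W(k)$. We write $\sigma$ for Frobenius lifts. Suppose, for a contradiction, that the jumping locus is dense in a nonempty open set $V\subseteq B(L)$.

\subsection{Reduction to a polydisk}

The geometric generic fiber of $\cX_C$ has a smooth projective alteration \cite{dJ}, and both are defined over a finitely generated extension of $k$. Spreading out gives a smooth irreducible $k$-variety $S$, a smooth projective morphism $f\colon\cY\to S$, and dominant morphisms
\[
 B_C\longleftarrow B'\longrightarrow S,
\]
the first generically finite, with a map $\cY_{B'}\to\cX_{B'}$ that is an alteration on each fiber. Pullback and pushforward make $\NS(\cX_b)_\Q$ a direct summand of $\NS(\cY_b)_\Q$, compatibly with specialization. So $\cY$ jumps wherever $\cX$ does. In particular $n:=\dim S>0$. We are free to shrink $S$ and $B'$ and to replace their function fields by finite extensions.

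Let $\cE=R^2f_{\cris*}\cO$ be the convergent $F$-isocrystal of \cite[\S3]{Ogu}. We use three theorems.
\begin{enumerate}[(F1)]
\item The $F$-isocrystal $\cE$ is overconvergent \cite{Laz,Amb}. We need this only on a dense open subset.
\item After an alteration, an overconvergent $F$-isocrystal extends to a convergent logarithmic $F$-isocrystal with nilpotent residues, on a smooth projective compactification with strict normal crossings boundary \cite[Theorem~2.4.4]{Ked11}.
\item Restriction from such logarithmic $F$-isocrystals to convergent $F$-isocrystals on the interior is fully faithful \cite[Theorem~1.1]{Ked04}, \cite[Theorem~6.4.5]{Ked07}.
\end{enumerate}
So we may assume that $\cE$ extends as in (F2) to a compactification $\overline S$ of $S$.

Choose \'etale coordinates $z_1,\dots,z_d$ over $L$ on a dense open subset of $B$. We may assume that for some power $q$ of $p$, the $z_j^{1/q}$ are \'etale coordinates on $B'$. Take a point $b'\in B'(C)$ above a point of $V$. For large $N$, the equations $z_j^{1/q}=z_j^{1/q}(b')+t^Nu_j$ define a polydisk $D=\{u\in\cO_C^d\}$ in $B'(C)$. It maps homeomorphically onto an open subset of $B(C)$, and $\F_p[[t]]^d$ maps into $V$. Therefore
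\begin{equation}\label{E:dense}
 \text{every $u\in\F_p[[t]]^d$ is a limit of points of $D$ at which $\cY$ jumps.}
\end{equation}

By \defi{shrinking} $D$, we mean replacing $u$ by $u_0+t^Nu$ with $u_0\in\F_p[[t]]^d$. This preserves \eqref{E:dense}, and it can be used to make any given nonzero analytic function have constant absolute value.

Shrink so that all of $D$ reduces to one point $s_0\in\overline S(k)$. Choose local coordinates $x_1,\dots,x_n$ at $s_0$ such that the boundary lies in $x_1\cdots x_n=0$. The $x_i$ are nonzero functions on $D$, since $B'\to S$ is dominant. After shrinking again,
\begin{equation}\label{E:x}
 x_i(u)=x_i(0)\Bigl(1+\sum_{\alpha\ne0}c_{i\alpha}u^\alpha\Bigr),\qquad 0\ne x_i(0)\in\mm,\quad v(c_{i\alpha})\ge1.
\end{equation}

\subsection{Flat sections near the boundary}

Let $R=W[[x]]$, with $\sigma(x_i)=x_i^p$. Evaluating $\cE$ on $R$ gives a finite projective $R[1/p]$-module $M$. It has a connection with logarithmic poles along $x_1\cdots x_n=0$ and a horizontal isomorphism $\Phi\colon\sigma^*M\to M$. Write $M$ as a direct summand of $R[1/p]^h$, so that sections are column vectors and maps are matrices. On $M_0:=M/(x)M$ we have a Frobenius $\Phi_0$ and commuting nilpotent residues $N_i$. Put
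\[
 \Lambda:=\{\lambda\in M_0:\Phi_0\sigma(\lambda)=p\lambda\}.
\]
This is a finite-dimensional $\Q_p$-vector space.

We now use Dwork's trick. Since the residues are nilpotent, there is a unique formal isomorphism $\Theta=\sum\Theta_\beta x^\beta$ from $(M_0[[x]],\,d+\sum N_i\,dx_i/x_i)$ to the $(x)$-adic completion of $M$ with $\Theta_0=1$. Uniqueness gives
\begin{equation}\label{E:dwork}
 \Theta(x)=\Phi(x)\,\Theta^\sigma(x^p)\,\Phi_0^{-1}.
\end{equation}
The coefficients of $\Phi$ are bounded. So by induction, the $p$-adic valuation of $\Theta_\beta$ is at least $-c\log(2+|\beta|)$ for a constant $c$.

The group $1+\mm$ is divisible, so there is a retraction $\nu\colon C^\times\to1+\mm$ that is trivial on $k^\times$. For $a\in C^\times$ and $\epsilon\in1+p\bA$, define
\[
 \ell([a]\epsilon):=\log[\nu(a)]+\log\epsilon\in\bB.
\]
This is a homomorphism. It agrees with $\log$ when $a\in1+\mm$, it kills $[k^\times]$, and $\sigma\ell([a])=p\,\ell([a])$.

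A \defi{lift} of $u\in D$ is a tuple $\xi$ with $\xi_i\in[x_i(u)](1+p\bA)$. It defines a homomorphism $R\to\bA$ and a module $M_\xi:=M\otimes_R\bA\subseteq\bA[1/p]^h$. By base change, $M_\xi\otimes_\bA W(C)=H^2_\cris(\cY_u/W(C))[1/p]$. For $\lambda\in\Lambda$, put
\[
 \Sigma(\xi)\lambda:=\Theta(\xi)\exp\Bigl(-\sum_iN_i\,\ell(\xi_i)\Bigr)\lambda\ \in\ M_\xi\otimes_\bA\bB .
\]
We record two properties.
\begin{enumerate}[(P1)]
\item For two lifts $\xi,\xi'$ of $u$, the crystal structure gives an isomorphism $M_\xi\to M_{\xi'}$, defined by a Taylor series in the elements $\xi_i'/\xi_i-1\in p\bA$. Because the isocrystal is convergent, its matrix has entries in $p^{-c}\bA$ with $c$ independent of $u,\xi,\xi'$. It carries $\Sigma(\xi)\lambda$ to $\Sigma(\xi')\lambda$, since $\Theta(x)\exp(-\sum N_i\log x_i)\lambda$ is horizontal.
\item For the Teichm\"uller lift $\xi=[x(u)]$, the vector $s=\Sigma(\xi)\lambda$ satisfies $\Phi\sigma(s)=ps$. This follows from \eqref{E:dwork} and $N_i\Phi_0=p\Phi_0\sigma(N_i)$.
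\end{enumerate}

\begin{lemma}\label{L:chern}
Let $u\in D$ and $\LL\in\Pic\cY_u$. There is $\lambda\in\Lambda$ such that for every lift $\xi$ of $u$, the vector $\Sigma(\xi)\lambda$ lies in $M_\xi$ and equals $c_1(\LL)$.
\end{lemma}

\begin{proof}
The point and the line bundle are defined over a finitely generated extension of $k$ in $C$. By \cite{dJ}, after enlarging it, this is the function field of a smooth projective $k$-variety $T$ with a morphism to $\overline S$ and a strict normal crossings divisor whose complement $T^\circ$ has the following properties: $T^\circ$ maps to $S$, the $x_i$ are units on $T^\circ$, and $\LL$ extends to $\cY_{T^\circ}$. The Chern class is a morphism $\cO(-1)\to\cE|_{T^\circ}$. By (F3) it extends to $T$.

Our $C$-point of $T$ reduces to a closed point above $s_0$. In coordinates $y_j$ there adapted to the boundary, $x_i=\epsilon_i\prod_jy_j^{a_{ij}}$ with $\epsilon_i\in k[[y]]^\times$. Lift $\epsilon_i$ to $\tilde\epsilon_i\in W[[y]]$ with $\tilde\epsilon_i(0)=[\epsilon_i(0)]$, and put $\tilde x_i=\tilde\epsilon_i\prod_jy_j^{a_{ij}}$. These series vanish at $y=0$. The Chern class gives a horizontal section $\gamma\in M\otimes_RW[[y]]$.

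The vector $\exp\bigl(\sum_i N_i\log(\tilde\epsilon_i/\tilde\epsilon_i(0))\bigr)\Theta(\tilde x)^{-1}\gamma$ is horizontal for the constant logarithmic connection with nilpotent residues $\sum_ia_{ij}N_i$. So it is a constant $\lambda=\gamma(0)$ killed by these residues. That is,
\begin{equation}\label{E:gamma}
 \gamma=\Theta(\tilde x)\exp\Bigl(-\sum_iN_i\log\frac{\tilde\epsilon_i}{\tilde\epsilon_i(0)}\Bigr)\lambda,\qquad\sum_ia_{ij}N_i\lambda=0\ \text{ for all }j.
\end{equation}
For the lift $\sigma(y_j)=y_j^p$, the ratio $\sigma(\tilde x_i)/\tilde x_i^p$ equals $1$ at $y=0$. Hence Frobenius acts on the fiber at $y=0$ by $\Phi_0$, and $\lambda\in\Lambda$.

Now substitute for $y_j$ the Teichm\"uller lift of its value in $\mm\setminus\{0\}$. Then $\tilde x$ becomes a lift $\xi$ of $u$, and $\gamma$ becomes $c_1(\LL)\in M_\xi$. We have $\ell(\xi_i)=\log(\tilde\epsilon_i/\tilde\epsilon_i(0))+\sum_ja_{ij}\ell([y_j])$. So \eqref{E:gamma} says that $c_1(\LL)=\Sigma(\xi)\lambda$. Property (P1) handles the other lifts.
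\end{proof}

\subsection{Denominators and lifting}

The next lemma plays the role of the uniform bound in \cite[Theorem~1.0.4]{Chr}.

\begin{lemma}\label{L:denom}
After shrinking $D$, there is a constant $c$ with the following property. If $u\in D$ and $s\in M_{[x(u)]}$ satisfy $\Phi\sigma(s)=ps$ and $s\in\bA^h\setminus p\bA^h$, then $v_1(s)\le c$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the perfection of $\cO_C\langle u\rangle$. The Frobenius-equivariant map $R\to W(k[[x]])\to W(\mathcal A)$ specializes at each $u\in D$ to the Teichm\"uller lift. Iterating $\sigma(s)=p\Phi^{-1}s$ gives matrices $\Psi_i$ over $W(\mathcal A)[1/p]$ such that $\sigma^i(s)=\Psi_i(u)s$ for all $u$ and $s$ as in the statement.

Fix a coordinate index $j$. The $j$th rows of $\Psi_0,\dots,\Psi_h$ satisfy a linear relation with coefficients $e_0,\dots,e_h$ in the domain $W(\mathcal A)$, not all divisible by $p$. Thus $\sum_ie_i(u)\sigma^i(s_j)=0$. Modulo $p$, this reads $\sum_i\bar e_i(u)\bar s_j^{\,p^i}=0$.

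Let $g_j$ be the first $\bar e_i$ that is nonzero in $\mathcal A$. If $\bar s_j\ne0$, the equation shows that $\bar s_j$ divides $g_j(u)$ in $\cO_C$. Hence $v_1(s)\le v(\bar s_j)\le v(g_j(u))$. A power of $g_j$ is a nonzero analytic function, so shrinking makes each $v(g_j(u))$ constant and finite.
\end{proof}

\begin{lemma}[Morrow]\label{L:morrow}
Let $Y$ be the pullback of $\cY$ to $C[[z]]$ along an arc in $S$, and let $\LL$ be a line bundle on its special fiber. If $c_1(\LL)$ is the value at $z=0$ of a horizontal section $s$ of $H^2_\cris(Y/W(C)[[z]])[1/p]$, then a power of $\LL$ lifts to $Y$.
\end{lemma}

\begin{proof}
By \cite[Theorem~0.5]{Mor}, it suffices to lift $c_1(\LL)$ to $H^2_\cris(Y/W(C))[1/p]^{\varphi=p}$. We recall how hard Lefschetz gives this (cf.\ \cite[\S\S2--3]{Mor}). We may assume that the fibers are connected of dimension $m\ge2$. Writing $H^i=H^i_\cris(Y/W(C)[[z]])[1/p]$, we have exact sequences
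\[
 0\to\coker(\nabla|H^{i-1})\to H^i_\cris(Y/W(C))[1/p]\to\ker(\nabla|H^i)\to0.
\]
Let $\omega$ be a relatively ample class. Replacing $\LL$ by a twist of a power, we may assume $\omega^{m-1}c_1(\LL)=0$. A horizontal section is determined by its value at $0$, so $\omega^{m-1}s=0$ and $\varphi s=ps$. Since $\omega^{m-1}\colon H^1\to H^{2m-1}$ is bijective, $s$ has a unique lift killed by $\omega^{m-1}$. By uniqueness, $\varphi$ acts on this lift by $p$.
\end{proof}

\subsection{End of the proof}

Fix $D$ so that \eqref{E:dense}, \eqref{E:x}, and Lemma~\ref{L:denom} hold. Define
\[
 \xi_i(Z):=[x_i(0)]\Bigl(1+\sum_{\alpha\ne0}[c_{i\alpha}]Z^\alpha\Bigr)\in\bA[[Z]],\qquad s_\lambda(Z):=\Sigma(\xi(Z))\lambda\in\bB[[Z]]^h,
\]
where $\ell(\xi_i(Z))$ means $\ell([x_i(0)])+\log(1+\sum[c_{i\alpha}]Z^\alpha)$. For $u\in\mm^d$, the tuple $\xi([u])$ is a lift of $u$, and $s_\lambda([u])=\Sigma(\xi([u]))\lambda$.

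The coefficients of $\Theta$ and of $\log$ have logarithmic growth. The arguments substituted into them have $v_r\ge\theta$, for some $\theta>0$ independent of $r\ge1$. Since $\inf_{a\ge0}(\theta a-cr\log(2+a))\ge-c'r\log(2r)$ for a suitable $c'$, the map $\lambda\mapsto s_\lambda$ has moderate image on any lattice in $\Lambda$. Let
\[
 \Lambda_0:=\{\lambda\in\Lambda:s_\lambda\in\bA[[Z]][1/p]^h\},
\]
and let $\Lambda_1$ be a $\Z_p$-lattice in a complement to $\Lambda_0$.

Suppose that $\cY$ jumps at $u\in\mm^d$. We claim that Lemma~\ref{L:chern} produces some $\lambda\notin\Lambda_0$. Choose $\gamma_1,\dots,\gamma_d\in z\F_p[[z]]$ algebraically independent over $\F_p$, hence over $C$, and lift them to $\tilde\gamma_j\in z\Z_p[[z]]$. The arc $u+\gamma(z)$ passes through the generic point of $B'$. If the element $\lambda$ attached to $\LL$ lies in $\Lambda_0$, then $s_\lambda([u]+\tilde\gamma(z))$ is a horizontal section as in Lemma~\ref{L:morrow}. So a power of $\LL$ lifts along the arc. This cannot happen for all $\LL$, since $\cY$ jumps at $u$. The claim follows.

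Subtracting the component of this $\lambda$ in $\Lambda_0$ and rescaling, we find a primitive $\lambda\in\Lambda_1$ with $s_\lambda([u])\in\bA[1/p]^h$. Use (P1) to move this vector to $s\in M_{[x(u)]}$. Moderateness bounds $v_1(s)$ from below, independently of $u$ and $\lambda$. If $s\ne0$, write $s=p^{-a}s'$ with $s'\in\bA^h\setminus p\bA^h$. By (P2) and Lemma~\ref{L:denom}, $v_1(s)\le c-a$, so $a$ is bounded above. Applying (P1) again, we obtain an integer $N$, independent of $u$, such that $p^Ns_\lambda([u])\in\bA^h$.

By \eqref{E:dense}, Proposition~\ref{P:seriesp} applies to the map $\lambda\mapsto p^Ns_\lambda$ on $\Lambda_1$. It yields a primitive element of $\Lambda_1$ lying in $\Lambda_0$. This contradiction proves Theorem~\ref{T:main}.

\section{Dense jumping loci over $p$-adic fields}\label{S:examples}

\begin{proof}[Proof of Theorem~\ref{T:sharp}(a)]
Let $E_0/\F_p$ be an ordinary elliptic curve, $E/\Z_p$ its canonical lift, and $R=\End E_0=\End E$. The ring $R$ acts on the \'etale and connected parts of $E_0[p^\infty]$ through conjugate embeddings $\iota,\bar\iota\colon R\to\Z_p$, which are distinct modulo $p$. Put $n=[L:\Q_p]+1$. Let $A_0=E_0\times E_0^n$, with the product polarization, and let $R$ act on it, through complex conjugation on the first factor.

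By Serre--Tate theory \cite{Kat}, the deformations of $E_0$ form a one-dimensional formal group $G$ over $\Z_p$. The polarized deformations of $A_0$ are the symmetric matrices $(q_{ij})_{0\le i,j\le n}$ with entries in $G$. The action of $R$ lifts exactly when all entries vanish other than $q_j:=q_{0j}=q_{j0}$ for $j\ge1$. The $R$-linear homomorphisms $E_0\to A_0$ over $\overline{\F}_p$ are the tuples $a\in R^n$. Such a tuple lifts to a homomorphism from $E$ exactly when $\sum_j\iota(a_j)q_j=0$.

The moduli stack of principally polarized abelian schemes with $R$-action is thus smooth over $\Z_p$ at $A_0$. Choose a connected smooth chart with an $\F_p$-point above $A_0$ \cite[Th\'eor\`eme~6.3]{LMB}. Let $A\to B$ be the resulting family over $L$. On the residue polydisk of that point, $(q_1,\dots,q_n)$ is a continuous open surjection onto $G(\mm_L)^n$.

The group $G(\mm_L)$ has an open subgroup isomorphic to $\Z_p^{n-1}$. Among the $n$-tuples in this subgroup, some are independent over the countable ring $\iota(R)$. So there is no nonzero $R$-linear homomorphism from $E$ to the geometric generic fiber of $A$. On the other hand, the tuples in $(\Z^{n-1})^n$ are dense, and they are dependent over $\Z$. Above these, the rank of $\Hom(E,A_b)$ jumps, and hence so does
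\[
 \rho(E\times A_b)=1+\rho(A_b)+\rk\Hom(E,A_b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}(b)]
Take the fiber square of the Legendre family. It has $b_2=6$ and generic Picard number $3$, and it jumps at the CM points.

Let $E_0$ be a supersingular Legendre curve over $\F_{p^2}$. Its Frobenius is $p$ times an automorphism fixing $E_0[2]$, so it is $\pm p$. Hence all endomorphisms are defined over $\F_{p^2}$. The quaternion division algebra $\Delta=\End E_0\otimes\Q_p$ acts $L$-linearly on $H=H^1_\cris(E_0/\cO_L)[1/p]$. By Grothendieck--Messing theory, the Hodge line identifies the $L$-points of the residue disk of $E_0$ with an open set of lines in $H$. An endomorphism has a nonzero multiple that lifts exactly when it preserves the line.

For any line $l$, the map $\Delta/\Q_p\to\Hom_L(l,H/l)$ goes from a $\Q_p$-vector space of dimension $3$ to one of dimension $2$. So some nonscalar $\alpha\in\Delta$ preserves $l$. Its eigenvalues are distinct, because $\Delta$ is a division algebra. By Hensel's lemma, elements of $\End E_0\otimes\Q$ near $\alpha$ have $L$-rational eigenlines near $l$. Thus the CM points are dense in the $L$-points of the residue disk.
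\end{proof}

\section{The local description of the jumping locus}\label{S:local}

This section proves Theorem~\ref{T:local} and is independent of the previous ones. As in the lifting theorems of \cite{BO,Yam}, the obstruction to lifting a line bundle is measured by a logarithm. Here we work on the generic fiber.

On a smooth quasi-compact separated rigid space $Y$ over $K$, define a sheaf $\cG$ by
\[
 0\to\cO\xrightarrow{\ \exp\ }\cO^\times\otimes\Q\to\cG\to0,
\]
where $\exp$ sends $f$ to $\exp(p^nf)\otimes p^{-n}$ for large $n$. Take all cohomology groups in the direct limit over finite extensions of $K$, and put $P(Y)=H^1(Y,\cG)$. We have an exact sequence
\begin{equation}\label{E:P}
 H^1(Y,\cO)\to(\Pic Y)_\Q\to P(Y)\xrightarrow{\ \delta\ }H^2(Y,\cO).
\end{equation}
If $Y$ is affinoid, then $H^0(Y,\cG)=\cO(Y)^\times_\Q/\exp\cO(Y)$ and $P(Y)=(\Pic Y)_\Q$.

In Theorem~\ref{T:local}, we may enlarge $K$ so that $b_0$ is rational, and replace $B$ by a smooth connected neighborhood of $b_0$.

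\begin{lemma}\label{L:constant}
There is a closed polydisk $D$ around $b_0$ such that $P(\cX_{D'})\to P(\cX_b)$ is bijective for every closed polydisk $D'\subseteq D$ and every $b\in D'(\overline K)$.
\end{lemma}

\begin{proof}
First let $Y$ be a smooth affinoid. We claim that pullback $H^i(Y,\cG)\to H^i(Y\times D',\cG)$ is bijective for $i=0,1$ (cf.\ \cite{vdP}). It is injective because the projection has a section. A unit on $Y\times D'$ is a unit on $Y$ times $1+f$ with $|f|_{\sup}<1$, and a power of $1+f$ is an exponential. This settles $i=0$.

A line bundle on $Y\times D'$ is trivial on the fiber over each Berkovich point of $Y$, since Tate algebras are factorial. Approximating a generator, we see that it is trivial over a neighborhood of that point. So it is trivialized over a finite affinoid cover of $Y$. By the case $i=0$, its transition functions in $\cG$ come from $Y$. This settles $i=1$.

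Now cover $\cX_D$ by finitely many affinoids having \'etale coordinates relative to $D$. Let $Y_I$ be an intersection of some of these. Then $Y_I$ and $(Y_I)_{b_0}\times D$ are \'etale over the same relative polydisk and have the same fiber over $b_0$. By Hensel's lemma, they are isomorphic over $D$ once $D$ is small; this is Kiehl's tubular neighborhood theorem \cite[Theorem~1.18]{Kie}. Hence restriction from $(Y_I)_{D'}$ to $(Y_I)_b$ is bijective on $H^0(\cG)$ and $H^1(\cG)$. The lemma follows from the five lemma, applied to the sequence
\[
 0\to\check H^1(\underline H^0(\cG))\to H^1(\cG)\to\check H^0(\underline H^1(\cG))\to\check H^2(\underline H^0(\cG))
\]
for this cover.
\end{proof}

\begin{lemma}\label{L:finite}
If $Y$ is a smooth proper $K$-variety, then $\delta(P(Y))$ is finite-dimensional over $\Q$.
\end{lemma}

\begin{proof}
We may assume that the residue field $k$ is algebraically closed. Pullback along an alteration is injective on $H^2(\cO)$. So by \cite{dJ}, we may assume that $Y$ has a projective strictly semistable model $\mathfrak Y$, with special fiber $Y_k=\bigcup Y_i$.

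Let $K'/K$ have degree $e$ and uniformizer $\pi$. The normal scheme $\mathfrak Y_{\cO_{K'}}$ is locally \'etale over $x_1\cdots x_m=\pi^e$, with possibly further free variables. Setting $x_i=y_i^e$ and $y_1\cdots y_m=\pi$ gives a finite regular cover. By taking norms, every rank $1$ reflexive module on a formal affine open of $\mathfrak Y_{\cO_{K'}}$ locally has a free reflexive power. So, for the specialization map $\mathrm{sp}\colon Y_{K'}\to Y_k$, we have $R^1\mathrm{sp}_*\cG=0$.

Orders of vanishing along the $Y_i$ give an exact sequence of Zariski sheaves
\[
 0\to\cO_{Y_k}^\times\otimes\Q\to\mathrm{sp}_*\cG\to\bigoplus_i\Q_{Y_i}\to0.
\]
The last sheaf is flasque. Hence $(\Pic Y_k)_\Q\to P(Y)$ is surjective.

To compute $\delta$ on $\Pic Y_k$, lift a cocycle to units on the formal completion of $\mathfrak Y$, and take the logarithm of its coboundary. The denominators of these logarithms are bounded. So $\delta(\Pic Y_k)$ lies in a finitely generated $\cO_K$-submodule of $H^2(Y,\cO)$. Since $p^n\Pic^0Y_k$ is $p$-divisible for large $n$, the map $\delta$ kills $\Pic^0Y_k$. Finally, the N\'eron--Severi group of the proper scheme $Y_k$ is finitely generated.
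\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
In characteristic $0$, the sheaves $R^if_*\cO_\cX$ are locally free and commute with base change. Take $D$ as in Lemma~\ref{L:constant}, small enough that they are free. Put $U=D(\overline K)$ and $P=P(\cX_D)$. Then $\delta(P)$ consists of tuples of power series. For $b\in U$, let $\Lambda_b\subseteq\delta(P)$ be the subspace of tuples vanishing at $b$.

The map $H^1(\cX_D,\cO)\to H^1(\cX_b,\cO)$ is surjective. So Lemma~\ref{L:constant} and \eqref{E:P} give
\[
 \Lambda_b\simeq\coker\bigl((\Pic\cX_D)_\Q\to(\Pic\cX_b)_\Q\bigr).
\]
An element of $\Pic^0\cX_b$ extends over a smaller polydisk $D'$ around $b$, since the relative $\Pic^0$ is smooth. By Lemma~\ref{L:constant} for $D'$, the corresponding element of $\Lambda_b$ vanishes on $D'$, so it is zero. Therefore
\[
 \dim_\Q\Lambda_b=\rho(\cX_b)-\rho_D,
\]
where $\rho_D$ is the rank of the image of $\Pic\cX_D$ in $\NS\cX_b$. This rank is independent of $b$, because de Rham Chern classes are flat.

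Taking $b=b_0$ and using Lemma~\ref{L:finite}, we see that $\delta(P)$ is finite-dimensional. Let $\Lambda$ be the $\Z$-span of a basis. The jumping locus lies in a countable union of proper subvarieties, and $\Lambda$ is countable. By Baire's theorem, some $b\in D(K)$ is a nonjumping point with $\Lambda_b=0$. Hence $\rho_D=\rho(\cX_\eta)$. So a point $b\in U$ jumps exactly when $\Lambda_b\ne0$, that is, when some nonzero element of $\Lambda$ vanishes at $b$.
\end{proof}

\end{document}
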